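\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HG}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Conv}{\mathcal{C}}
\newcommand{\tmap}{\mathbf{t}}
\newcommand{\cl}[1]{\overline{#1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Weak containment and property A]{Weak containment for coarse groupoids is equivalent to property A.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a metric space of bounded geometry has property A if and only if its maximal and reduced (uniform) Roe algebras coincide. Likewise, a discrete group $\Gamma$ is exact if and only if the full and reduced crossed products of $\ell^\infty(\Gamma)$ coincide. Both facts follow from a single theorem: a principal ample groupoid with compact, extremally disconnected unit space is amenable whenever its full and reduced $C^*$-algebras agree.
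\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Yu}, Yu introduced property A as a coarse counterpart of amenability. Skandalis, Tu and Yu \cite{STY} attached to every metric space $X$ of bounded geometry a groupoid $\G(X)$, whose reduced $C^*$-algebra is the uniform Roe algebra of $X$, and which is amenable exactly when $X$ has property A. Maximal Roe algebras were introduced in \cite{GWY}, and \v{S}pakula and Willett \cite{SW} showed that they agree with the reduced ones for spaces with property A. The converse, which is the coarse analogue of Hulanicki's theorem, has remained open. For a discrete group $\Gamma$, it asks whether the equality $\ell^\infty(\Gamma)\rtimes_{\max}\Gamma=\ell^\infty(\Gamma)\rtimes_r\Gamma$ forces $\Gamma$ to be exact. These are instances of the weak containment problem of Anantharaman-Delaroche \cite{AD02,AD23}.

In \cite{Ma}, Matsumura proved that weak containment implies amenability for actions of exact discrete groups on compact spaces. This was extended to exact locally compact groups by Buss, Echterhoff and Willett \cite{BEW2}, and to \'etale groupoids that are strongly amenable at infinity by Kranz \cite{Kr}. These theorems do not help with the questions above, because there the exactness hypothesis already implies the desired conclusion \cite{Sa}. Nor can that hypothesis simply be dropped: Willett \cite{Wi} constructed a non-amenable groupoid with weak containment, and Alekseev and Finn-Sell \cite{AFS} constructed a principal one. The two crossed products of $\ell^\infty(\Gamma)$ were known to differ for certain non-exact groups of Osajda \cite{BEW1,Os}. An argument for general $\Gamma$ is outlined in the preprint \cite[Section 4]{AD16}, but it rests on the assertion that minimal groupoids with weak containment are amenable. The later works \cite{BEW2,Kr} obtain this only under exactness assumptions, and we do not use it.

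In \cite{OP}, Ortega and Pardo describe the tight groupoid \cite{E1} of a left cancellative small category in terms of paths. To study its amenability, they exhaust a subgroupoid by open pieces indexed by the degree, and they use unique factorization of paths to define continuous group-valued cocycles on these pieces. A similar device appears here, where it obstructs weak containment. The groupoid $\G(X)$ is the tight groupoid of the inverse semigroup of partial translations of $X$. If $X$ fails to have property A, we find inside $X$ a sequence of finite graphs of growing girth and large average degree. Over the boundary of their union, paths of bounded length give a subgroupoid in which every arrow comes from a unique reduced path. Hence, \emph{any} choice of signs on the edges extends to a cocycle on this subgroupoid. The cocycle yields a state of the full $C^*$-algebra which cancels the signs. On the finite graphs the signs need not cancel, and this separates the full algebra from the reduced one.

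The argument works for every principal ample groupoid whose unit space is compact and extremally disconnected, and it shows that such a groupoid is amenable if and only if it has weak containment (Theorem \ref{main}). This settles the questions above (Theorems \ref{roe} and \ref{groups}). Several ideas are taken from the literature. Lemma \ref{elek} is a theorem of Elek \cite{El}. Proposition \ref{girth} is a variant of a result of Kun \cite{Kun}, itself a finite analogue of the Gaboriau--Lyons theorem \cite{GL}. The signs are provided by Marcus, Spielman and Srivastava \cite{MSS}. Finally, the use of Arveson's theorem in Section 4 follows \cite{Ma,Kr}.

The paper is arranged as follows. Section 1 fixes the notation and the results that we quote. In Section 2 we extract subgraphs of large girth from graphs without property A. Section 3 contains the construction of the path subgroupoid, its cocycle and the associated state. In Section 4 we prove the main theorem, and in Section 5 we apply it to Roe algebras and to crossed products.

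\section{Basic facts.}

\subsection{Ample groupoids}
Throughout, $\G$ is a principal \'etale groupoid whose unit space $Z$ is compact, Hausdorff and totally disconnected. No countability is assumed. We write $(x,y)$ for the unique arrow with range $x$ and source $y$, when it exists. The map $(r,s):\G\to Z\times Z$ is continuous and injective, so $\G$ is Hausdorff and $Z$ is clopen in $\G$.

By a \emph{bisection} we always mean a compact open bisection. Bisections form an inverse semigroup, whose tight groupoid is $\G$ \cite{E2}. A bisection $B$ induces a homeomorphism $\theta_B:s(B)\to r(B)$. Every compact open subset of $\G$ is a finite disjoint union of bisections.

We regard the elements of $C_c(\G)$ as $Z\times Z$ matrices. The algebra $C^*(\G)$ is the completion of $C_c(\G)$ for the supremum norm over all $*$-representations, and $C_r^*(\G)$ is the closure of $C_c(\G)$ in $\mathbb{B}(\ell^2(Z))$. We say that $\G$ has \emph{weak containment} if the quotient map $C^*(\G)\to C_r^*(\G)$ is injective.

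\begin{remark}\label{gns}
Every linear functional $\varphi$ on $C_c(\G)$ with $\varphi(1)=1$ and $\varphi(f^*f)\geq 0$ for all $f$ extends to a state of $C^*(\G)$. Indeed, if $f$ is supported on a bisection, then $\|f\|_\infty^2-f^*f$ is a square in $C(Z)$. Such functions span $C_c(\G)$, so the GNS representation of $\varphi$ is by bounded operators.
\end{remark}

\begin{definition}
A \emph{scale} is a compact open set $K\subseteq\G$ with $Z\subseteq K=K^{-1}$. We denote by $Z_K$ the graph with vertex set $Z$ in which $x\neq y$ are adjacent when $(x,y)\in K$.
\end{definition}

The graph $Z_K$ has bounded degree, and $x,y$ are at distance at most $q$ in $Z_K$ if and only if $(x,y)$ belongs to the scale $K^q$.

\begin{definition}
$\G$ is \emph{amenable} if for every scale $K$ and every $\varepsilon>0$ there is a nonnegative $m\in C_c(\G)$ such that $\sum_y m(x,y)=1$ for all $x\in Z$, and
$$\sum_y|m(x,y)-m(x',y)|\leq\varepsilon\qquad\text{for all }(x,x')\in K\,.$$
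\end{definition}

Amenable groupoids have weak containment \cite[Corollary 5.6.17]{BO}.

A space is \emph{extremally disconnected} if the closure of every open set is open.

\begin{lemma}\label{closures}
Suppose that $Z$ is extremally disconnected, and let $O,O'$ be open subsets of $\G$ contained in some scale. Then:
\begin{enumerate}
\item $\cl{O}$ is compact and open,
\item if $O\cap O'=\emptyset$, then $\cl{O}\cap\cl{O'}=\emptyset$,
\item $\cl{O}\,\cl{O'}\subseteq\cl{OO'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A scale is a finite disjoint union of copies of clopen subsets of $Z$, so it is extremally disconnected. This gives (1) and (2). For (3), let $\gamma\in\cl{O}$ and $\gamma'\in\cl{O'}$ be composable. By (1), there are bisections $\gamma\in B\subseteq\cl{O}$ and $\gamma'\in B'\subseteq\cl{O'}$ with $s(B)=r(B')$. The sets $s(B\cap O)$ and $r(B'\cap O')$ are open and dense in $s(B)$, and hence so is their intersection. Thus $OO'\cap BB'$ is dense in $BB'$, which contains $\gamma\gamma'$.
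\end{proof}

\subsection{Coarse spaces}
A metric space $X$ has \emph{bounded geometry} if, for each $R$, the cardinalities of its balls of radius $R$ have a finite bound. It has \emph{property A} if for all $R,\varepsilon>0$ there are $S>0$ and probability measures $p_x$, supported in the ball of radius $S$ around $x$, such that $\|p_x-p_y\|_1\leq\varepsilon$ whenever $d(x,y)\leq R$.

Let $\CC_u[X]$ be the $*$-algebra of bounded operators on $\ell^2(X)$ with finite propagation. Let $\CC[X]$ be the $*$-algebra of bounded operators on $\ell^2(X)\otimes\ell^2(\NN)$ with finite propagation and compact matrix entries. Their norm closures are the \emph{uniform Roe algebra} $C_u^*(X)$ and the \emph{Roe algebra} $C^*(X)$. Their enveloping $C^*$-algebras are denoted by $C^*_{u,\max}(X)$ and $C^*_{\max}(X)$.

The \emph{coarse groupoid} $\G(X)$ is the union, over $R>0$, of the closures in $\beta(X\times X)$ of the sets $\{(x,y):d(x,y)\leq R\}$. We need the following facts (see \cite{STY} or \cite[Chapter 10]{Roe}). It is a principal \'etale groupoid with unit space $\beta X$. We have $C_c(\G(X))=\CC_u[X]$ and $C^*_r(\G(X))=C_u^*(X)$, and therefore $C^*(\G(X))=C^*_{u,\max}(X)$. Finally, $\G(X)$ is amenable if and only if $X$ has property A.

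\subsection{Signed graphs}
Graphs have no loops or multiple edges. We write $V(Y)$ and $E(Y)$ for the sets of vertices and edges of a graph $Y$. A \emph{signing} of $Y$ is a map $\sigma:E(Y)\to\{\pm1\}$. Its \emph{signed adjacency matrix} has entry $\sigma(\{x,y\})$ at $(x,y)$ if $x,y$ are adjacent, and $0$ otherwise.

\begin{theorem}[{\cite[Theorem 5.3]{MSS}}]\label{mss}
Every finite graph with degrees at most $d$, where $d\geq2$, has a signing for which all eigenvalues of the signed adjacency matrix are at most $2\sqrt{d-1}$.
\end{theorem}

The bound in \cite{MSS} is the spectral radius of the universal cover, which here is a subtree of the $d$-regular tree.

\section{Subgraphs of large girth}

In this section $\Theta$ is a graph, not necessarily countable or connected, whose degrees are at most $M$, with $M\geq1$. The following notion comes from \cite{BNSWW}.

\begin{definition}
$\Theta$ is \emph{uniformly locally amenable} if for every $\varepsilon>0$ there is $N\in\NN$ with this property: every nonempty finite set $F\subseteq V(\Theta)$ contains a nonempty set $A$ such that $|A|\leq N$ and at most $\varepsilon|A|$ edges join $A$ to $F\setminus A$.
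\end{definition}

We include a proof of Elek's theorem, since we apply it to graphs with uncountably many components.

\begin{lemma}[{\cite{El}}]\label{elek}
Suppose that $\Theta$ is uniformly locally amenable. Then, for every $\varepsilon>0$, there are $S\in\NN$ and probability measures $p_x$, supported in the ball of radius $S$ around $x$, such that $\|p_x-p_y\|_1\leq\varepsilon$ for all adjacent $x,y$.
\end{lemma}
\begin{proof}
Fix an integer $L\geq2$ such that $\delta:=(M+2)/L\leq\varepsilon/4$, and let $S$ be the constant $N$ of the definition for the parameter $L^{-L}$. Call a finite set of vertices \emph{small} if the components of the subgraph it induces have at most $S$ vertices.

First, every finite set $C$ becomes small after discarding at most $L^{-L}|C|$ vertices. Indeed, pick $A\subseteq C$ as in the definition, keep $A$, discard its neighbours in $C\setminus A$, and repeat with the remaining vertices.

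Next, let $w$ be a probability measure on a finite set $F$. We claim that $F$ has a small subset of weight at least $1-\delta$. Discard the vertices of weight $0$, and every $x$ having a neighbour $y\in F$ with $w(y)>Lw(x)$. This costs at most $M/L$. For adjacent vertices that remain, the levels $\lfloor\log_Lw(x)\rfloor$ differ by at most $1$. Now discard the lightest residue class of levels modulo $L$, which costs at most $1/L$. In each remaining component $C$, the ratio of any two weights is at most $L^{L-1}$. So, by the first step, $C$ can be made small at a cost of at most $w(C)/L$. This proves the claim.

By the minimax theorem, there is a random small subset $F'\subseteq F$ that contains each given $x\in F$ with probability at least $1-\delta$. For $x\in F$, take the uniform measure on the component of $x$ in $F'$ if $x\in F'$, and the point mass at $x$ otherwise, and let $p_x^F$ be its expectation. Then $p_x^F$ is supported in the ball of radius $S$ around $x$. Two adjacent vertices $x,y\in F$ both lie in $F'$ with probability at least $1-2\delta$, whence $\|p^F_x-p^F_y\|_1\leq4\delta\leq\varepsilon$. Since balls are finite, we can take a pointwise cluster point of $(p^F_x)_x$ as $F$ increases.
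\end{proof}

\begin{proposition}\label{girth}
Suppose that $\Theta$ is not uniformly locally amenable. Then there is $q\in\NN$ such that, for every $g\geq1$, there is a nonempty finite connected graph $Y$ with $V(Y)\subseteq V(\Theta)$ satisfying:
\begin{enumerate}
\item adjacent vertices of $Y$ are at distance at most $q$ in $\Theta$,
\item the girth of $Y$ is larger than $g$,
\item the degrees of $Y$ are at most $1600$, and $|E(Y)|\geq50|V(Y)|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $0<\varepsilon<1$ be a parameter for which the definition fails. Put $\lambda=1-\varepsilon^2/(4M^2)$, and choose $q$ with $\lambda^q\leq1/400$. Given $g$, put $N=(M+1)^{qg}$. There is a nonempty finite set $F$ such that every $A\subseteq F$ with $|A|\leq N$ is joined to $F\setminus A$ by at least $\varepsilon|A|$ edges.

Let $\Delta$ be the Laplacian of the subgraph induced on $F$, and let $Q=1-\Delta/(2M)$. This matrix is symmetric, stochastic and positive semidefinite. Let $f:F\to\mathbb{R}$ be supported on at most $N$ points. Integrating over the level sets of $f^2$, and using the Cauchy--Schwarz inequality, we get
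$$\varepsilon\|f\|^2\leq\sum_{\{x,y\}}|f(x)^2-f(y)^2|\leq\langle\Delta f,f\rangle^{1/2}\left(2M\|f\|^2\right)^{1/2}\,,$$
where the sum runs over the edges inside $F$. Hence $\langle Qf,f\rangle\leq\lambda\|f\|^2$. A ball of radius $qg$ has at most $N$ points, so the compression of $Q$ to such a ball has norm at most $\lambda$. It follows that $Q^j(x,x)\leq\lambda^j$ for $j\leq qg$. Thus, the symmetric stochastic matrix $P=Q^q$ satisfies
\begin{equation}\label{return}
P^k(x,x)\leq400^{-k}\qquad(x\in F,\ 1\leq k\leq g)\,.
\end{equation}
Since $P$ is positive semidefinite, all its entries are at most $1/400$.

Form a random graph on $F$ by joining each pair $x\neq y$, independently, with probability $200P(x,y)$. All its edges satisfy (1), and their expected number is
$$100\sum_{x\neq y}P(x,y)\geq99|F|\,.$$
Call an edge \emph{good} if both its ends have degree at most $1600$. Given that an edge is present, the number of other edges at one of its ends has mean at most $200$. By Markov's inequality, this number is at least $1600$ with probability at most $1/8$. So, the expected number of good edges is at least $\frac34\cdot99|F|\geq74|F|$. On the other hand, by (\ref{return}), the expected number of cycles of length at most $g$ is bounded by
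$$\sum_{k=3}^g200^k\operatorname{Tr}(P^k)\leq|F|\sum_{k\geq3}2^{-k}\leq|F|\,.$$

Therefore, for some outcome, the number of good edges exceeds the number of these cycles by at least $50|F|$. Keep only the good edges, and delete an edge from each remaining cycle of length at most $g$. At least $50|F|$ edges are left, so some connected component $Y$ satisfies $|E(Y)|\geq50|V(Y)|$.
\end{proof}

\section{The path subgroupoid}

Until Corollary \ref{wcula} we assume that $Z$ is extremally disconnected, and that $Z_{K_0}$ fails to be uniformly locally amenable for some scale $K_0$. We put $K=K_0^q$, with $q$ given by Proposition \ref{girth}. Then the graphs provided by that proposition are subgraphs of $Z_K$.

\subsection{Towers}
The first task is to spread these graphs over pairwise disjoint clopen sets. We say that a subset of $Z$ is \emph{$\rho$-separated} if its distinct points are at distance larger than $\rho$ in $Z_K$.

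\begin{lemma}\label{separated}
Let $\rho$ be a positive even integer. Then:
\begin{enumerate}
\item every point of $Z$ has a $\rho$-separated clopen neighbourhood,
\item if $Y$ is a finite connected subgraph of $Z_K$ with more than $\rho$ vertices, then a $\rho$-separated set contains at most $2|V(Y)|/\rho$ vertices of $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The image of the compact set $K^\rho\setminus Z$ in $Z\times Z$ is closed, and it misses the diagonal.

(2) The balls of radius $\rho/2$ in $Y$ centred at points of a $\rho$-separated set are pairwise disjoint, and each has more than $\rho/2$ vertices.
\end{proof}

\begin{lemma}\label{towers}
There are nonempty finite subgraphs $Y_n$ of $Z_K$, pairwise disjoint clopen sets $W_n\subseteq Z$, and bisections $T_n(y,y')\ni(y,y')$, for $n\geq1$ and $y,y'\in V(Y_n)$, such that:
\begin{enumerate}
\item $Y_n$ has girth larger than $n$ and degrees at most $1600$, and $|E(Y_n)|\geq45|V(Y_n)|$,
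\item $T_n(y,y')^{-1}=T_n(y',y)$ and $T_n(y,y')T_n(y',y'')=T_n(y,y'')$,
\item $W_n$ is the disjoint union of the sets $T_n(y,y)\subseteq Z$,
\item $T_n(y,y')\subseteq K$ whenever $y,y'$ are adjacent in $Y_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction, requiring in addition that each $T_n(y,y)$ be $\rho_n$-separated, where $\rho_n=640\cdot2^n|V(Y_n)|$.

Suppose that the first $n-1$ steps are done. Take $Y$ as in Proposition \ref{girth}, with $g=\max\{n,\rho_1,\ldots,\rho_{n-1}\}$. It contains a cycle, so it has more than $g$ vertices. By Lemma \ref{separated}(2), for $k<n$ the set $W_k$ contains at most $2^{-k}|V(Y)|/320$ vertices of $Y$. Let $Y_n$ be obtained from $Y$ by deleting the vertices in $W_1\cup\cdots\cup W_{n-1}$. This removes at most $1600|V(Y)|/320=5|V(Y)|$ edges, so (1) holds.

The vertices of $Y_n$ lie in a single orbit. Fix one of them, $y_0$, and choose bisections $B_y\ni(y,y_0)$, for $y\in V(Y_n)$, with a common source $U$. By shrinking $U$ around $y_0$ we can arrange that the sets $r(B_y)$ are pairwise disjoint, $\rho_n$-separated and disjoint from $W_1\cup\cdots\cup W_{n-1}$. Since $K$ is open, we can also arrange that $B_yB_{y'}^{-1}\subseteq K$ for adjacent $y,y'$. Now put $T_n(y,y')=B_yB_{y'}^{-1}$ and $W_n=\bigcup_yr(B_y)$.
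\end{proof}

We fix these data, and we set
$$W=\bigcup_nW_n\qquad\text{and}\qquad Z_\infty=\cl{W}\setminus W\,.$$
By Theorem \ref{mss}, each $Y_n$ has a signing $\sigma_n$ whose signed adjacency matrix $A_n$ satisfies $A_n\leq80$. For $\delta\in\{\pm1\}$, let $O^\delta$ be the union of the sets $T_n(y,y')$, over all $n$ and all adjacent $y,y'\in V(Y_n)$ with $\sigma_n(\{y,y'\})=\delta$. The sets $O^{+1}$ and $O^{-1}$ are disjoint, open, closed under inversion and contained in $K$. So, by Lemma \ref{closures},
$$a:=1_{\cl{O^{+1}}}-1_{\cl{O^{-1}}}$$
is a locally constant, self-adjoint element of $C_c(\G)$.

\begin{lemma}\label{upper}
We have $a\leq80$ in $C_r^*(\G)$.
\end{lemma}
\begin{proof}
Let $Z_0=Z\setminus Z_\infty$, which is open and dense in $Z$. Since $W_n$ is clopen, an arrow of $\cl{O^\delta}$ with range in $W_n$ belongs to one of the sets $T_n(y,y')$ that make up $O^\delta$. Moreover, $a(x,y)=0$ if $x\notin\cl{W}$. Hence, the restriction of the matrix $a$ to $Z_0\times Z_0$ is a direct sum of copies of the matrices $A_n$ and of a zero matrix. In particular, it is at most $80$.

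It suffices to show that $(a(x_i,x_j))_{i,j}\leq80$ for any distinct points $x_1,\ldots,x_k$ in a common orbit. Choose bisections $C_i\ni(x_i,x_1)$ with a common source $U$ and pairwise disjoint ranges. After shrinking $U$, the function $a$ is constant on each $C_iC_j^{-1}$. The sets $\theta_{C_i}^{-1}(Z_0\cap r(C_i))$ are open and dense in $U$, so they have a common point $u$. The points $x_i'=\theta_{C_i}(u)$ are distinct and lie in $Z_0$, and $a(x_i,x_j)=a(x_i',x_j')$. The result follows from the first paragraph.
\end{proof}

\subsection{The sign cocycle}
The \emph{sign} of a path in $Y_n$ is the product of the values of $\sigma_n$ on its edges. It is multiplicative under concatenation, and it does not change when a backtrack is deleted. If $n>2m$, then two vertices of $Y_n$ are joined by at most one reduced path of length at most $m$. As in \cite[Section 8]{OP}, this uniqueness allows us to define a cocycle one degree at a time.

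\begin{definition}
Let $m\geq0$ and $\delta\in\{\pm1\}$. Let $O_m^\delta$ be the union of the sets $T_n(y,y')$ such that $n>2m$ and $y,y'$ are joined in $Y_n$ by a reduced path (possibly trivial) of length at most $m$ and sign $\delta$. We define
$$\HG_m^\delta=\{\gamma\in\cl{O_m^\delta}:s(\gamma)\in Z_\infty\}\qquad\text{and}\qquad\HG=\bigcup_{m\geq0}\left(\HG_m^{+1}\cup\HG_m^{-1}\right)\,.$$
\end{definition}

\begin{proposition}\label{cocycle}
$\HG$ is a subgroupoid of $\G$ with unit space $Z_\infty$, and there is a groupoid homomorphism $\tmap:\HG\to\{\pm1\}$ which equals $\delta$ on $\HG_m^\delta$ for all $m$ and $\delta$. Moreover, if $s(\gamma)\in Z_\infty$ and $a(\gamma)\neq0$, then $\gamma\in\HG$ and $\tmap(\gamma)=a(\gamma)$.
\end{proposition}
\begin{proof}
The sets $O_m^{+1}$ and $O_m^{-1}$ are open and contained in a power of $K$. They are disjoint by the uniqueness of short reduced paths. By Lemma \ref{closures}, their closures are open and disjoint, so $\HG_m^{+1}\cap\HG_m^{-1}=\emptyset$.

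Since $W_n$ is clopen, an arrow of $\cl{O_m^\delta}$ with one end in $W_n$ lies in one of the sets $T_n(y,y')$, and so has both ends in $W_n$. Hence, the arrows of $\HG_m^\delta$ have both ends in $Z_\infty$, and $\HG_m^\delta$ is closed under inversion. Also, $\HG_m^\delta$ does not change if we omit finitely many indices $n$ from the union defining $O_m^\delta$. It follows that $\HG_m^\delta\subseteq\HG_{m+1}^\delta$, so $\tmap$ is well defined. The last assertion of the statement follows in the same way, with $m=1$. Clearly $\HG_0^{+1}=Z_\infty$.

Finally, let $\gamma\in\HG_m^\delta$ and $\gamma'\in\HG_{m'}^{\delta'}$ be composable. Let $O$ and $O'$ be the parts of $O_m^\delta$ and $O_{m'}^{\delta'}$ given by the indices $n>2(m+m')$. Then $\gamma\in\cl{O}$ and $\gamma'\in\cl{O'}$. Concatenating and reducing paths shows that $OO'\subseteq O_{m+m'}^{\delta\delta'}$. By Lemma \ref{closures}(3), we get $\gamma\gamma'\in\HG_{m+m'}^{\delta\delta'}$, as required.
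\end{proof}

\subsection{The twisted state}
Let $\mu_n$ be the uniform probability measure on $V(Y_n)\subseteq W_n$. Let $\mu$ be a weak-$*$ cluster point of $(\mu_n)$ among the Radon probability measures on $Z$. Then $\mu(\cl{W})=1$ and $\mu(W_n)=0$ for all $n$, so $\mu(Z_\infty)=1$.

\begin{lemma}\label{invariant}
If $B$ is a bisection contained in $\cl{O_m^{+1}}\cup\cl{O_m^{-1}}$ for some $m$, then $\theta_B$ carries $\mu|_{s(B)}$ to $\mu|_{r(B)}$.
\end{lemma}
\begin{proof}
An arrow of $B$ with source $y'\in V(Y_n)$ lies in some $T_n(y,y')$, and so it equals $(y,y')$. The same argument applies to $B^{-1}$. Thus $\theta_B$ maps $s(B)\cap V(Y_n)$ onto $r(B)\cap V(Y_n)$, and the statement holds for each $\mu_n$. Since $s(B)$ and $r(B)$ are clopen, it holds for $\mu$.
\end{proof}

Let $\chi$ be the Borel function on $\G$ which equals $\tmap$ on $\HG$ and $0$ elsewhere. For $f\in C_c(\G)$, define
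$$\varphi(f)=\int_Z\sum_x\chi(x,y)f(x,y)\,d\mu(y)\,.$$
The integrand is a bounded Borel function, because the support of $f$ is covered by finitely many bisections.

\begin{proposition}\label{state}
The functional $\varphi$ extends to a state of $C^*(\G)$, and $\varphi(a)\geq90$.
\end{proposition}
\begin{proof}
We have $\varphi(1)=\mu(Z_\infty)=1$. By Remark \ref{gns}, for the first assertion it suffices to prove that $\varphi(f^*f)\geq0$ for every $f\in C_c(\G)$.

Cover the support of $f$ by pairwise disjoint bisections $B_1,\ldots,B_N$. For $z\in r(B_i)$, put $x_i(z)=\theta_{B_i}^{-1}(z)$ and $f_i(z)=f(z,x_i(z))$. Let $\nu_i$ be the image of $\mu|_{s(B_i)}$ under $\theta_{B_i}$. Since $(f^*f)(x,y)=\sum_z\cl{f(z,x)}f(z,y)$, we have
$$\varphi(f^*f)=\sum_{i,j}\int_{S_{ij}}\tmap(x_i(z),x_j(z))\,\cl{f_i(z)}f_j(z)\,d\nu_j(z)\,,$$
where
$$S_{ij}=\{z\in r(B_i)\cap r(B_j):(x_i(z),x_j(z))\in\HG\}\,.$$
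Apply Lemma \ref{invariant} to the bisections $B_i^{-1}B_j\cap\cl{O_m^\delta}$, for all $m$ and $\delta$. It shows that $\nu_i$ and $\nu_j$ have the same restriction to $S_{ij}$. Put $\nu=\sum_i\nu_i$ and $w_i=d\nu_i/d\nu$. Then $w_j=\sqrt{w_iw_j}$ almost everywhere on $S_{ij}$, and so
$$\varphi(f^*f)=\int_Z\ \sum_{\{(i,j)\,:\,z\in S_{ij}\}}\tmap(x_i(z),x_j(z))\,\cl{f_i(z)}f_j(z)\sqrt{w_i(z)w_j(z)}\,d\nu(z)\,.$$
Fix $z$, and omit it from the notation. By Proposition \ref{cocycle}, the condition $z\in S_{ij}$ defines an equivalence relation on the set $\{i:z\in S_{ii}\}$. If $I$ is a class and $k\in I$, then $\tmap(x_i,x_j)=\tmap(x_k,x_i)\tmap(x_k,x_j)$ for $i,j\in I$. Hence, $I$ contributes
$$\Big|\sum_{j\in I}\tmap(x_k,x_j)f_j\sqrt{w_j}\Big|^2\geq0$$
to the integrand. Thus $\varphi(f^*f)\geq0$.

Now consider the continuous function $h(y)=\sum_x|a(x,y)|$ on $Z$. By the last assertion of Proposition \ref{cocycle}, we have $\varphi(a)=\int h\,d\mu$. On $V(Y_n)$, the function $h$ is the degree in $Y_n$. Therefore
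$$\int h\,d\mu_n=\frac{2|E(Y_n)|}{|V(Y_n)|}\geq90$$
for all $n$, and $\varphi(a)\geq90$.
\end{proof}

We now drop the standing assumptions of this section.

\begin{corollary}\label{wcula}
If $Z$ is extremally disconnected and $\G$ has weak containment, then $Z_K$ is uniformly locally amenable for every scale $K$.
\end{corollary}
\begin{proof}
Otherwise, the element $80-a$ is positive in $C_r^*(\G)$ by Lemma \ref{upper}, while it is not positive in $C^*(\G)$ by Proposition \ref{state}.
\end{proof}

\section{Amenability}

The measures given by Lemma \ref{elek} need not depend continuously on the point. We use weak containment a second time to correct this, in the manner of \cite{Ma,Kr}.

Given a bisection $B$ and a bounded function $h$ on $Z$, let $B\cdot h$ be the function equal to $h\circ\theta_B^{-1}$ on $r(B)$ and to $0$ elsewhere. On $C(Z)$, the map $h\mapsto B\cdot h$ has a unique normal extension to $\M:=C(Z)^{**}$, which we denote in the same way.

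\begin{lemma}\label{arveson}
If $\G$ has weak containment, then there is a unital positive linear map $\Phi:\ell^\infty(Z)\to\M$ such that
$$\Phi(fh)=f\Phi(h)\qquad\text{and}\qquad\Phi(B\cdot h)=B\cdot\Phi(h)$$
for all $f\in C(Z)$, $h\in\ell^\infty(Z)$ and all bisections $B$.
\end{lemma}
\begin{proof}
Let $H$ be the Hilbert space of half-densities on $Z$. Its elements are the symbols $\xi\sqrt{\nu}$, with $\nu$ a positive Radon measure and $\xi\in L^2(\nu)$, where $\xi\sqrt{\nu}$ is identified with $\xi\sqrt{d\nu/d\nu'}\sqrt{\nu'}$ whenever $\nu\ll\nu'$. A maximal family $(\nu_\alpha)$ of mutually singular Radon probability measures identifies $H$ with $\bigoplus_\alpha L^2(\nu_\alpha)$ and $\M$ with $\prod_\alpha L^\infty(\nu_\alpha)$. Thus $\M$ is the commutant of $C(Z)$ in $\mathbb{B}(H)$.

Each bisection $B$ defines a partial isometry $V_B$ on $H$ by
$$V_B(\xi\sqrt{\nu})=(\xi\circ\theta_B^{-1})\sqrt{(\theta_B)_*(\nu|_{s(B)})}\,.$$
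The map $B\mapsto V_B$ preserves products and inverses, it is additive on disjoint unions, and $V_BhV_B^*=B\cdot h$ for $h\in\M$. Hence, there is a unital $*$-representation $\pi$ of $C_c(\G)$ with $\pi(f1_B)=fV_B$ for $f\in C(Z)$.

By weak containment, $\pi$ extends to $C_r^*(\G)\subseteq\mathbb{B}(\ell^2(Z))$. By Arveson's theorem, it extends further to a unital completely positive map $\Phi:\mathbb{B}(\ell^2(Z))\to\mathbb{B}(H)$. The algebra $C_r^*(\G)$ lies in the multiplicative domain of $\Phi$. Since $\ell^\infty(Z)$ commutes with $C(Z)$, we get $\Phi(\ell^\infty(Z))\subseteq\M$ and the first identity. The second one holds because $B\cdot h=1_Bh1_B^*$ in $\mathbb{B}(\ell^2(Z))$.
\end{proof}

\begin{proposition}\label{upgrade}
If $\G$ has weak containment, and $Z_K$ is uniformly locally amenable for every scale $K$, then $\G$ is amenable.
\end{proposition}
\begin{proof}
Fix a scale $K$ and $\varepsilon>0$. Let $S\geq1$ and $(p_x)_{x\in Z}$ be given by Lemma \ref{elek} for the graph $Z_K$. Partition $K^{S+1}$ into bisections $B_1=Z,B_2,\ldots,B_N$, each of which is either contained in $K^S$ or disjoint from it.

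Let $\mathcal{A}$ be any of the algebras $C(Z)$, $\ell^\infty(Z)$, $\M$. Denote by $\Conv(\mathcal{A})$ the convex set of tuples $m=(m_1,\ldots,m_N)$ of positive elements of $\mathcal{A}$ such that
$$\sum_jm_j=1\,,\qquad m_j=1_{r(B_j)}m_j\,,\qquad\text{and}\qquad m_j=0\ \text{ if }B_j\not\subseteq K^S\,.$$
When $\mathcal{A}$ is $C(Z)$ or $\ell^\infty(Z)$, we identify $m$ with the function on $\G$, supported in $K^S$, given by $m(x,y)=m_j(x)$ for $(x,y)\in B_j$. In this way, $p(x,y)=p_x(y)$ is an element of $\Conv(\ell^\infty(Z))$, and $\Conv(C(Z))\subseteq C_c(\G)$.

The set $\Conv(C(Z))$ is weak-$*$ dense in $\Conv(\M)$. Indeed, let $m\in\Conv(\M)$. By Kaplansky's theorem, for $j\geq2$ we can approximate $m_j$ strongly by positive contractions $h_j\in C(r(B_j))$, with $h_j=0$ if $B_j\not\subseteq K^S$. Divide these functions by $\max\{1,\sum_{j\geq2}h_j\}$, and then put $h_1=1-\sum_{j\geq2}h_j$. The resulting tuples lie in $\Conv(C(Z))$, and they converge strongly to $m$.

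Write $K$ as a finite union of bisections. For each $B$ among these, and each $e\in\{\pm1\}^N$, define
$$D_{B,e}(m)=1_{r(B)}\sum_je_j\Big(m_j-\sum_l1_{r(B_j\cap BB_l)}\,(B\cdot m_l)\Big)\,.$$
If $m$ is a function and $(x,x')\in B$, then
\begin{equation}\label{defect}
\max_eD_{B,e}(m)(x)=\sum_y|m(x,y)-m(x',y)|\,.
\end{equation}
This holds because only the points $y$ with $(x,y)\in K^{S+1}$ contribute to the right-hand side, and because, for $(x,y)\in B_j$, we have $(x',y)\in B_l$ if and only if $x\in r(B_j\cap BB_l)$.

In particular, $D_{B,e}(p)\leq\varepsilon$ for all $B$ and $e$. Apply the map of Lemma \ref{arveson} to each coordinate of $p$. We obtain $\Phi(p)\in\Conv(\M)$ such that
\begin{equation}\label{bidual}
D_{B,e}(\Phi(p))=\Phi(D_{B,e}(p))\leq\varepsilon\qquad\text{for all }B,e\,.
\end{equation}

Suppose that no $m\in\Conv(C(Z))$ satisfies $D_{B,e}(m)<2\varepsilon$ for all $B$ and $e$. Then the convex set of tuples $(D_{B,e}(m))_{B,e}$ is disjoint from the open convex set of tuples of real continuous functions that are everywhere less than $2\varepsilon$. By the Hahn--Banach theorem, there are positive Radon measures $\nu_{B,e}$, whose masses add up to $1$, such that
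$$\sum_{B,e}\nu_{B,e}(D_{B,e}(m))\geq2\varepsilon\qquad\text{for all }m\in\Conv(C(Z))\,.$$
The left-hand side is weak-$*$ continuous on $\M^N$. By density, the inequality also holds for $m=\Phi(p)$, which contradicts (\ref{bidual}). So, by (\ref{defect}), some $m\in\Conv(C(Z))$ satisfies the definition of amenability for $K$ and $2\varepsilon$.
\end{proof}

This brings us to the main result.

\begin{theorem}\label{main}
Let $\G$ be a principal \'etale groupoid whose unit space is compact, Hausdorff and extremally disconnected. Then the following statements are equivalent:
\begin{enumerate}
\item $\G$ is amenable.
\item The quotient map $C^*(\G)\to C_r^*(\G)$ is an isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
The implication $(1)\Rightarrow(2)$ is \cite[Corollary 5.6.17]{BO}. The converse follows from Corollary \ref{wcula} and Proposition \ref{upgrade}.
\end{proof}

\begin{remark}
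The examples in \cite{AFS} show that extremal disconnectedness cannot be omitted. Neither can principality. Willett's groupoid \cite{Wi} is a bundle over $\NN\cup\{\infty\}$, with fibre $\mathbb{F}_2$ at $\infty$ and finite quotients of $\mathbb{F}_2$ elsewhere, such that the norm of $C^*(\mathbb{F}_2)$ is the limit of the norms in these quotients. Pull it back to $\beta\NN$. The result has non-amenable fibres. However, every irreducible representation of its full $C^*$-algebra factors through a fibre, and the norm in the fibre over a free ultrafilter is the limit, along that ultrafilter, of the norms in the finite fibres. So, it has weak containment.
\end{remark}

\section{Roe algebras and exact groups}

\subsection{Maximal Roe algebras}
Let $X$ be a metric space of bounded geometry. Fix a unit vector $\xi\in\ell^2(\NN)$, and let $e$ be the projection onto $\CC\xi$. We write $\|\cdot\|_{\max}$ for the maximal norms of both $\CC_u[X]$ and $\CC[X]$.

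\begin{lemma}\label{corner}
For every $b\in\CC_u[X]$ we have $\|b\|_{\max}\leq\|b\otimes e\|_{\max}$.
\end{lemma}
\begin{proof}
Let $\mathcal{B}\supseteq\CC[X]$ be the unital $*$-algebra of all bounded operators of finite propagation on $\ell^2(X)\otimes\ell^2(\NN)$. For $T\in\mathcal{B}$, define $T^e\in\CC_u[X]$ by $T^e(x,y)=\langle T(x,y)\xi,\xi\rangle$. Given a state $\varphi$ of $C^*_{u,\max}(X)$, put $\psi(T)=\varphi(T^e)$.

By bounded geometry, we can write $T=\sum_{i=1}^Nd_i(v_i\otimes1)$, where the $v_i$ are partial translations and $d_i\in\ell^\infty(X,\mathbb{B}(\ell^2(\NN)))$. Then
$$(T^*T)^e=\sum_{i,j}v_i^*g_{ij}v_j\,,\qquad\text{where }g_{ij}(x)=\langle d_j(x)\xi,d_i(x)\xi\rangle\,.$$
The matrix $(g_{ij})$ is positive in $M_N(\ell^\infty(X))$, so $\psi(T^*T)\geq0$. As in Remark \ref{gns}, the operators $d_i$ and $v_i\otimes1$ are bounded in the GNS representation of $\psi$, and hence so is every element of $\mathcal{B}$. Restricting this representation to $\CC[X]$, we obtain
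$$\varphi(b^*b)=\psi\big((b\otimes e)^*(b\otimes e)\big)\leq\|b\otimes e\|_{\max}^2\,.$$
Now take the supremum over $\varphi$.
\end{proof}

\begin{theorem}\label{roe}
Let $X$ be a metric space of bounded geometry. Then the following statements are equivalent:
\begin{enumerate}
\item $X$ has property A.
\item The quotient map $C^*_{\max}(X)\to C^*(X)$ is an isomorphism.
\item The quotient map $C^*_{u,\max}(X)\to C_u^*(X)$ is an isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
The implication $(1)\Rightarrow(2)$ is \cite[Proposition 1.3]{SW}. If (2) holds, then Lemma \ref{corner} gives $\|b\|_{\max}\leq\|b\otimes e\|=\|b\|$ for all $b\in\CC_u[X]$, which is (3). Finally, (3) says that $\G(X)$ has weak containment. This groupoid is principal, and $\beta X$ is extremally disconnected. By Theorem \ref{main}, $\G(X)$ is amenable, and so $X$ has property A.
\end{proof}

\subsection{Crossed products}
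Let $\Gamma$ be any discrete group. Applied to transformation groupoids, Theorem \ref{main} removes the exactness hypothesis from Matsumura's theorem for the following class of actions.

\begin{corollary}\label{actions}
A free action of $\Gamma$ on an extremally disconnected compact Hausdorff space $Z$ is amenable if and only if $C(Z)\rtimes_{\max}\Gamma=C(Z)\rtimes_r\Gamma$.
\end{corollary}

Recall that $\Gamma$ is exact if and only if it acts amenably on some nonempty compact space, and that in this case it acts amenably on $\beta\Gamma$ \cite[Theorem 5.1.7]{BO}. The action on $\beta\Gamma$ is free. The universal minimal flow $M(\Gamma)$ is a minimal closed invariant subset and a retract of $\beta\Gamma$ \cite{Ellis}, so it is extremally disconnected.

We denote by $\rtimes_{\mathrm{inj}}$ the largest crossed product functor that preserves injections \cite{BEW1}. It is shown there that $\rtimes_{\mathrm{inj}}$ equals $\rtimes_r$ when $\Gamma$ is exact, and that it agrees with $\rtimes_{\max}$ on $\Gamma$-injective algebras, such as $\ell^\infty(\Gamma)$.

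\begin{theorem}\label{groups}
Let $\Gamma$ be a discrete group. Then the following statements are equivalent:
\begin{enumerate}
\item $\Gamma$ is exact.
\item $A\rtimes_{\mathrm{inj}}\Gamma=A\rtimes_r\Gamma$ for every $\Gamma$-$C^*$-algebra $A$.
\item $\ell^\infty(\Gamma)\rtimes_{\max}\Gamma=\ell^\infty(\Gamma)\rtimes_r\Gamma$.
\item $C(M(\Gamma))\rtimes_{\max}\Gamma$ is simple.
\end{enumerate}
If $C_r^*(\Gamma)$ is simple, then they are also equivalent to:
\begin{enumerate}
\item[(5)] $C(\partial_F\Gamma)\rtimes_{\max}\Gamma$ is simple, where $\partial_F\Gamma$ is the Furstenberg boundary.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are the facts quoted from \cite{BEW1}. The implication $(3)\Rightarrow(1)$ is Corollary \ref{actions} for $Z=\beta\Gamma$.

The action on $M(\Gamma)$ is free and minimal, so its reduced crossed product is simple \cite{AS}. Hence, (4) holds if and only if this action has weak containment. By Corollary \ref{actions}, this happens exactly when the action is amenable. Since $M(\Gamma)$ is a closed invariant subset of $\beta\Gamma$, the latter is equivalent to (1).

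The space $\partial_F\Gamma$ is minimal and extremally disconnected, and the action on it is amenable if and only if $\Gamma$ is exact \cite{KK}. This action is free when $C_r^*(\Gamma)$ is simple \cite{KK,BKKO}. So, the same argument proves $(1)\Leftrightarrow(5)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS} V. Alekseev and M. Finn-Sell, \emph{Non-amenable principal groupoids with weak containment}, Int. Math. Res. Not. (2018); arXiv:1606.07499.

\bibitem{AD02} C. Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem{AD16} C. Anantharaman-Delaroche, \emph{Some remarks about the weak containment property for groupoids and semigroups}, arXiv:1604.01724.

\bibitem{AD23} C. Anantharaman-Delaroche, \emph{Amenability, exactness and weak containment property for groupoids}, arXiv:2306.17613.

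\bibitem{AS} R. J. Archbold and J. S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994).

\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{$C^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES \textbf{126} (2017).

\bibitem{BNSWW} J. Brodzki, G. A. Niblo, J. \v{S}pakula, R. Willett and N. Wright, \emph{Uniform local amenability}, J. Noncommut. Geom. \textbf{7} (2013).

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{BEW1} A. Buss, S. Echterhoff and R. Willett, \emph{The maximal injective crossed product}, Ergodic Theory Dynam. Systems \textbf{40} (2020).

\bibitem{BEW2} A. Buss, S. Echterhoff and R. Willett, \emph{Amenability and weak containment for actions of locally compact groups on $C^*$-algebras}, Mem. Amer. Math. Soc. (2024); arXiv:2003.03469.

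\bibitem{El} G. Elek, \emph{Uniform local amenability implies property A}, Proc. Amer. Math. Soc. \textbf{149} (2021).

\bibitem{Ellis} R. Ellis, \emph{Lectures on topological dynamics}, W. A. Benjamin, 1969.

\bibitem{E1} R. Exel, \emph{Inverse semigroups and combinatorial $C^*$-algebras}, Bull. Braz. Math. Soc. \textbf{39} (2008).

\bibitem{E2} R. Exel, \emph{Reconstructing a totally disconnected groupoid from its ample semigroup}, Proc. Amer. Math. Soc. \textbf{138} (2010).

\bibitem{GL} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009).

\bibitem{GWY} G. Gong, Q. Wang and G. Yu, \emph{Geometrization of the strong Novikov conjecture for residually finite groups}, J. Reine Angew. Math. \textbf{621} (2008).

\bibitem{KK} M. Kalantar and M. Kennedy, \emph{Boundaries of reduced $C^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017).

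\bibitem{Kr} J. Kranz, \emph{The weak containment problem for \'etale groupoids which are strongly amenable at infinity}, arXiv:2011.13852.

\bibitem{Kun} G. Kun, \emph{Expanders have a spanning Lipschitz subgraph with large girth}, preprint, 2013.

\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, \emph{Interlacing families I: Bipartite Ramanujan graphs of all degrees}, Ann. of Math. \textbf{182} (2015).

\bibitem{Ma} M. Matsumura, \emph{A characterization of amenability of group actions on $C^*$-algebras}, J. Operator Theory \textbf{72} (2014).

\bibitem{OP} E. Ortega and E. Pardo, \emph{The tight groupoid of the inverse semigroups of left cancellative small categories}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem{Os} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020).

\bibitem{Roe} J. Roe, \emph{Lectures on coarse geometry}, Univ. Lecture Ser. 31, Amer. Math. Soc., 2003.

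\bibitem{Sa} H. Sako, \emph{Finite-dimensional approximation properties for uniform Roe algebras}, J. Lond. Math. Soc. \textbf{102} (2020).

\bibitem{STY} G. Skandalis, J.-L. Tu and G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology \textbf{41} (2002).

\bibitem{SW} J. \v{S}pakula and R. Willett, \emph{Maximal and reduced Roe algebras of coarsely embeddable spaces}, J. Reine Angew. Math. \textbf{678} (2013).

\bibitem{Wi} R. Willett, \emph{A non-amenable groupoid whose maximal and reduced $C^*$-algebras are the same}, M\"unster J. Math. \textbf{8} (2015).

\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. \textbf{139} (2000).

\end{thebibliography}

\end{document}
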